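\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\rk}{\operatorname{rk}}

\title{Counting Labelled Well-Quasi-Ordered Classes by Definability:\\
Canonical Decompositions and Algebraicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A hereditary class of finite structures may remain well-quasi-ordered
when the elements of its members are given labels. In verification, this
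condition makes backward reachability terminate, because every upward
closed set of configurations is then described by a formula. In
enumeration, it holds for several large families of permutation classes
with algebraic generating functions. Brignall and Vatter asked whether
it always implies algebraicity.

We prove that it does, for permutation classes and, more generally, for
hereditary classes of linearly ordered binary structures. The
well-quasi-ordering yields a defining formula and a bound on
clique-width. The main new step shows that ordered structures of bounded
clique-width have canonical decompositions, definable in monadic
second-order logic. It follows that every definable class of such
structures has an algebraic generating function. For a hereditary class,
equations for this function can be computed from a finite list of
forbidden substructures.
\end{abstract}

\section{Introduction}

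A permutation class is a set of permutations closed under taking
patterns, and a basic problem is to explain which classes have algebraic
generating functions (see, e.g., \cite{V}). Algebraicity is known for
classes with finitely many simple permutations \cite{AA}, for geometric
grid classes \cite{AABRV}, and for the subclasses of their substitution
closures \cite{ARV}. All these classes are well-quasi-ordered, and Vatter
conjectured that this is the reason \cite{V}. Brignall and Vatter refuted
the conjecture by constructing well-quasi-ordered classes with
uncountably many different enumerations \cite{BV2}. The classes just
listed, however, have the stronger property of being \emph{labelled}
well-quasi-ordered, and Brignall and Vatter asked whether this property
suffices \cite{BV1,BV2}.

\subsection{Configurations and generating functions}

Labelled structures also arise in verification. For Ghilardi and Ranise
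\cite{GR}, a configuration is a finite structure of indexes carrying an
array of values, and configurations are compared by embeddings. If this
comparison is a well-quasi-ordering, then an upward closed set has
finitely many minimal members, and their diagrams define it. A
combinatorial hypothesis thus becomes a statement of definability, after
which one can work with formulae alone. They use this to prove
termination of backward reachability. We use it to count, and obtain the
following result (Theorem~\ref{th:main}).

\begin{quote}\em
Every hereditary, labelled well-quasi-ordered class of linearly ordered
binary structures has an algebraic generating function. In particular,
so does every labelled well-quasi-ordered permutation class.
\end{quote}

The plan is to put the class in bijection with a regular language of
trees. Three things are needed:
\begin{enumerate}[(i)]
\item membership in the class is expressed by a sentence;
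\item the members are described by trees over a finite alphabet;
\item among the trees describing a member, a formula selects exactly one.
\end{enumerate}
The passage from well-quasi-orderings to diagrams gives (i). We derive
(ii) from a recent theorem of Duron, M\"ahlmann and Toru\'nczyk
\cite{DMT}. The difficulty lies in (iii): without it we would be counting
descriptions, and one structure usually has many.

\subsection{Canonical decompositions of ordered structures}

Boja\'nczyk and Pilipczuk \cite{BP} showed that decompositions of graphs
of bounded treewidth can be defined in monadic second-order logic (MSO).
With Grohe they obtained an analogue for bounded \emph{linear}
clique-width and left the case of bounded clique-width open \cite{BGP}.
We settle that case for ordered structures (Theorem~\ref{th:canon}).

The proof defines, inside a possibly dense structure, a graph of bounded
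treewidth that has an edge in every rectangle of large rank. Its edges
are pivots of Gaussian elimination. Pivots depend on where the
elimination starts, and allowing all starting points can produce a dense
graph. We keep only the pivots on which many well separated starting
points agree.

\subsection*{How to read the paper}

After the preliminaries of Section~\ref{sec:prelim} there are two
independent tracks.
\begin{itemize}
\item The \emph{semantic track}, Section~\ref{sec:sem}, derives (i) and
(ii) from the well-quasi-ordering.
\item The \emph{logical track}, Section~\ref{sec:canon}, proves (iii) for
all ordered structures of bounded clique-width.
\end{itemize}
They meet in Section~\ref{sec:enum}. Section~\ref{sec:disc} discusses the
scope of the results and earlier work.

\section{Formal Preliminaries}\label{sec:prelim}

We assume familiarity with MSO, treewidth, clique-width and MSO
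transductions, as presented in \cite{CE}. All structures are finite and
non-empty. Matrices and ranks are over the two-element field.

\subsection{Ordered structures and embeddings}

Fix $r\ge1$. An \emph{ordered structure} is a tuple
$A=(V,<,R_1,\dots,R_r)$, where $<$ is a linear order and the $R_a$ are
binary relations. Properties of single elements can be coded by the loops
$R_a(x,x)$. We write $M_a$ for the adjacency matrix of $R_a$, and
$M_a[I,J]$ for its submatrix with rows $I$ and columns $J$.

An \emph{embedding} is an injection that preserves and reflects all the
relations. Classes are closed under isomorphism, and a class is
\emph{hereditary} if it is closed under substructures. Its
\emph{generating function} is $\sum_{n\ge1}c_nz^n$, where $c_n$ counts its
$n$-element members up to isomorphism.

\begin{example}
A permutation $\pi$ of length $n$ is the structure
$(\{1,\dots,n\},<,R_1)$ in which $R_1(i,j)$ means $\pi(i)<\pi(j)$.
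Embeddings are occurrences of patterns, so permutation classes are
hereditary classes. Hereditary classes of ordered graphs and of ordered
tournaments are further examples.
\end{example}

\subsection{Thin sets and width}

The definitions in this subsection apply to any structure with unary and
binary relations. Let $X$ be a subset of its domain $V$. Two elements of
$X$ lie in the same \emph{class of $X$} if they stand in the same binary
relations, in both directions, to each element outside $X$. In an ordered
structure, $<$ counts as one of these relations. The set $X$ is
\emph{$k$-thin} if $X$ and $V\setminus X$ each have at most $k$ classes.
A pair \emph{crosses} $X$ if exactly one of its elements is in $X$.

A \emph{hierarchy} is a family of non-empty subsets of $V$ such that
\begin{itemize}
\item it contains $V$ and all singletons;
\item any two members are nested or disjoint;
\item each member that is not a singleton is the union of two smaller
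members, its \emph{children}.
\end{itemize}
The \emph{width} of a structure is the least $k$ for which it has a
hierarchy of $k$-thin sets. Bounded width is the same as bounded
clique-width. The only part of this equivalence used in our proofs is
that a graph of clique-width at most $c$ has width at most $2^c$, as the
vertex sets of the subterms of a clique-width expression show.

\begin{lemma}\label{lem:thin}
Let $X$ be a subset of an ordered structure.
\begin{enumerate}[\rm(a)]
\item If $X$ is $k$-thin, then $X$ and $V\setminus X$ are unions of at
most $k$ intervals each, and fewer than $2k$ consecutive pairs cross $X$.
Moreover, all matrices $M_a[X,V\setminus X]$ and $M_a[V\setminus X,X]$
have rank at most $k$.
\item If at most $p$ consecutive pairs cross $X$ and these $2r$ matrices
have rank at most $q$, then $X$ is $(p+1)2^{2rq}$-thin.
\end{enumerate}
\end{lemma}
\begin{proof}
Elements of $X$ with an outside element between them are in different
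classes, and likewise for the complement. Each of the matrices has at
most $k$ distinct rows. This gives (a). For (b), the class of an element
is determined by its interval and by one row or column in each of the
$2r$ matrices. A matrix of rank at most $q$ has at most $2^q$ distinct
rows and at most $2^q$ distinct columns.
\end{proof}

The next lemma is a standard form of the Feferman--Vaught theorem. Its
proof is recalled in Appendix~\ref{app}.

\begin{lemma}\label{lem:fv}
For each MSO formula $\varphi(\bar x;\bar y)$ with first-order free
variables and each $k$, there is $N$ with the following property. If $X$
is $k$-thin in a structure over the signature of $\varphi$, then the
tuples $\bar a$ from $X$ give rise to at most $N$ different sets
\[
\{\bar b \text{ from } V\setminus X : \varphi(\bar a;\bar b)\}.
\]
\end{lemma}

\subsection{Results from the literature}

\begin{fact}[\cite{DMT}]\label{f:dmt}
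Let $\mathcal G$ be a hereditary class of graphs. Suppose that its
members, with vertices labelled from a two-element set, are
well-quasi-ordered by label-preserving induced subgraph embeddings. Then
$\mathcal G$ has bounded clique-width.
\end{fact}

\begin{fact}[\cite{Vat,JST}]\label{f:mm}
Suppose that the vertex set of a graph has a hierarchy such that, for
each member, the crossing edges can be covered by $c\ge1$ vertices. Then
the graph has treewidth less than $3c$.
\end{fact}

\begin{fact}[\cite{BP}]\label{f:bp}
For each $t$ there are $t'$ and an MSO transduction that adds to its
input graph a rooted tree decomposition with bags of size at most $t'$,
and that has at least one output on every graph of treewidth at most $t$.
\end{fact}

In \cite{BP} graphs are given as incidence structures. On graphs of
bounded treewidth these are obtained from the adjacency relation by a
further MSO transduction \cite{CE}, so the difference is immaterial.

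For a node $u$ of a rooted tree decomposition, let $V_u$ be the set of
vertices that occur only in bags of the subtree at $u$. Translating back
through the transduction, we get an MSO formula $\lambda(X,\bar P)$ with
the following property. For every graph of treewidth at most $t$ and a
suitable tuple $\bar P$ of vertex sets, the sets satisfying
$\lambda(X,\bar P)$ are exactly the sets $V_u$ of a decomposition with
bags of size at most $t'$. We use Fact~\ref{f:bp} in this form.

\begin{fact}[\cite{TW}]\label{f:tw}
From an MSO sentence about finite ordered binary trees over a finite
alphabet, one can compute a deterministic bottom-up automaton accepting
its models. In particular, satisfiability of such sentences is decidable.
\end{fact}

\section{Well-Quasi-Ordering: a semantic analysis}\label{sec:sem}

\subsection{Configurations and their diagrams}

Let $\cC$ be a hereditary class of ordered structures and $E$ a finite
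set. Following \cite{GR}, a \emph{configuration} is a pair $(A,s)$ with
$A\in\cC$ and $s:V\to E$. We put $(A,s)\le(A',s')$ if some embedding
$\mu:A\to A'$ satisfies $s'\circ\mu=s$.

\begin{definition}
The class $\cC$ is \emph{labelled well-quasi-ordered} (lwqo) if, for each
finite $E$, every infinite sequence of configurations has terms
$(A_i,s_i)\le(A_j,s_j)$ with $i<j$.
\end{definition}

The definition in \cite{BV1} allows labels from an arbitrary
well-quasi-order. It implies ours, so our results apply to it.

Part (a) below is the correspondence between upward closed sets and
formulae from \cite[Section~4]{GR}. Part (b) is due to Pouzet \cite{P}.

\begin{proposition}\label{prop:def}
Let $\cC$ be hereditary and lwqo.
\begin{enumerate}[\rm(a)]
\item Every upward closed set of configurations is defined, among all
configurations, by an existential sentence.
\item The class $\cC$ is defined by finitely many forbidden
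substructures, and hence by a universal sentence.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) Up to isomorphism, the set has finitely many minimal members, and
each member lies above one of them. For each minimal member, form the
conjunction of all literals true of its elements, including those giving
their labels, and quantify existentially. The resulting sentence holds
exactly in the configurations above that member. Take the disjunction of
these sentences.

(b) Suppose that $B_1,B_2,\dots$ are pairwise non-isomorphic ordered
structures that are minimal outside $\cC$. We may assume that each has at
least two elements. Choose $x_i\in B_i$. After passing to a subsequence,
all $x_i$ carry the same loops. Label each element of $B_i-x_i\in\cC$ by
its relations to and from $x_i$, including the order. For some $i<j$
there is a label-preserving embedding of $B_i-x_i$ into $B_j-x_j$.
Sending $x_i$ to $x_j$ extends it to an embedding of $B_i$ into $B_j$.
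This embedding is onto by the minimality of $B_j$, a contradiction.
\end{proof}

\subsection{Boundedness of the width}

\begin{proposition}\label{prop:width}
Every hereditary lwqo class of ordered structures has bounded width.
\end{proposition}
\begin{proof}
For $A\in\cC$, define a graph $G(A)$ on $V\times\{0,\dots,r,*\}$ by
joining
\[
(u,0)\text{ to }(v,a)\ \text{ if }R_a(u,v)\ \ (1\le a\le r),
\qquad
(u,a)\text{ to }(v,*)\ \text{ if }u\le v\ \ (0\le a\le r).
\]
An induced subgraph of $G(A)$ labelled with two labels is described by a
configuration on $A$ with $3^{r+2}$ values: for each copy of an element,
record its label or its absence. Embeddings of these configurations give
label-preserving induced subgraph embeddings. Hence Fact~\ref{f:dmt}
applies to the hereditary closure of the graphs $G(A)$. So there is $c$
such that each $G(A)$ has a hierarchy of $c$-thin sets.

Colour the vertices of $G(A)$ by their layer, and identify $V$ with layer
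$0$. We have $u\le v$ iff each neighbour of $(v,0)$ in layer $*$ is a
neighbour of $(u,0)$. The vertex $(v,a)$ is the only one in layer $a$
with the same neighbours in layer $*$ as $(v,0)$. Therefore $<$, the
$R_a$ and their converses are defined on layer $0$ by fixed first-order
formulae.

The non-empty intersections of the members of the hierarchy with layer
$0$ form a hierarchy on $V$. Apply Lemma~\ref{lem:fv} in the coloured
graph to these formulae, for each member and for its complement. It
follows that the intersections are $k$-thin in $A$, with $k$ depending
only on $c$ and $r$.
\end{proof}

\section{Canonical Decompositions}\label{sec:canon}

\begin{assumption}
Throughout this section, $A$ is an ordered structure of width at most
$k$. All constants and formulae depend only on $k$ and $r$.
\end{assumption}

\subsection{Pivots}

A \emph{frame} consists of a matrix $M\in\{M_1,\dots,M_r\}$ and two orders
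$<_1$ and $<_2$, each of which is $<$ or its reverse. There are $4r$
frames. Rows are read in the order $<_1$ and columns in the order $<_2$.

Fix a frame and a pair $(g,h)\in V^2$, called an \emph{anchor}. For
$i\ge_1g$ and $j\ge_2h$, put
\[
\rho(i,j)=\rk M\bigl[[g,i],[h,j]\bigr].
\]
Write $i^-$ and $j^-$ for predecessors, and let $\rho$ be $0$ when a range
is empty. The pair $(i,j)$ is a \emph{pivot} of $(g,h)$ if
\[
\rho(i,j)-\rho(i^-,j)-\rho(i,j^-)+\rho(i^-,j^-)=1 .
\]
The pivots are the non-zero entries of the rank profile matrix of
\cite{DPS}. We need the following properties.

\begin{lemma}\label{lem:piv}\leavevmode
\begin{enumerate}[\rm(a)]
\item Each row and each column contains at most one pivot of a given
anchor.
\item The set $[g,i]\times[h,j]$ contains exactly $\rho(i,j)$ pivots of
$(g,h)$. Their rows are linearly independent in
$M\bigl[[g,i],[h,j]\bigr]$.
\item For each frame, an MSO formula says that $(i,j)$ is a pivot of
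$(g,h)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The difference $\rho(i,j)-\rho(i^-,j)$ is $0$ if, on the columns $[h,j]$,
row $i$ is in the span of the rows $[g,i^-]$. Otherwise it is $1$. It is
non-decreasing in $j$, and $(i,j)$ is a pivot exactly when it jumps at
$j$. This proves (a) for rows, and the definition is symmetric in rows
and columns.

Summing the differences over the rows gives the count in (b). Each row
counted is outside the span of all earlier rows, which gives
independence.

For (c), row $i$ is in the span of the earlier rows iff there is a set
$S\subseteq[g,i^-]$ such that each column in $[h,j]$ has an even number
of ones in the rows $S\cup\{i\}$. Parity is expressible in MSO in the
presence of a linear order.
\end{proof}

Let $N\ge1$ be a common bound from Lemma~\ref{lem:fv} for the pivot
formulae of all frames, under all divisions of $g,h,i,j$ into two groups.
For each frame and each $k$-thin set $Y$ we then have:
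\begin{description}
\item[(N1)] The anchors in $Y^2$ give rise to at most $N$ different sets
of pivots in $(V\setminus Y)^2$.
\item[(N2)] At most $N$ elements outside $Y$ occur as the row of a pivot
whose column and anchor lie in $Y$. The same holds with rows and columns
exchanged.
\end{description}
For (N2), observe that the sets counted in Lemma~\ref{lem:fv} have at
most one element, by Lemma~\ref{lem:piv}(a).

\subsection{The skeleton and its treewidth}

A \emph{rectangle} is a pair $(I,J)$ of non-empty intervals. Once a matrix
$M$ is fixed, the \emph{rank} of the rectangle is $\rk M[I,J]$. Two
rectangles $(I,J)$ and $(I',J')$ are \emph{separate} if
$I\cap I'=\emptyset$ and $J\cap J'=\emptyset$.

\begin{definition}\label{def:skel}
A pair $(i,j)$ is a \emph{stable pivot} if, in some frame, there are
pairwise separate rectangles $(I_1,J_1),\dots,(I_{4k},J_{4k})$ of rank
greater than $k$ and anchors $(g_s,h_s)\in I_s\times J_s$ such that
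$(i,j)$ is a pivot of all $4k$ anchors.

The \emph{skeleton} of $A$ is the graph $H$ on $V$ in which distinct
elements are adjacent if they are consecutive or if, in one of the two
orders, they form a stable pivot.
\end{definition}

Having rank greater than $k$ is a first-order property of the endpoints
of a rectangle. By Lemma~\ref{lem:piv}(c), the skeleton is therefore
defined by an MSO formula.

\begin{proposition}\label{prop:sparse}
The edges of $H$ that cross a $k$-thin set can be covered by
$c=2k+16rN$ vertices. Consequently, $H$ has treewidth less than $3c$.
\end{proposition}
\begin{proof}
Let $X$ be $k$-thin. Fewer than $2k$ consecutive pairs cross $X$, and we
cover each by one vertex.

Now let $(i,j)$ be a stable pivot crossing $X$, with rectangles and
anchors as in Definition~\ref{def:skel}. A consecutive pair is contained
in at most one $I_s$ and at most one $J_s$. Hence, for some $s$, neither
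$I_s$ nor $J_s$ contains a consecutive pair crossing $X$. Each of these
two intervals then lies on one side of $X$. They lie on the same side,
since otherwise their rectangle would have rank at most $k$.

Call this side $Y$, so that $Y$ is $X$ or $V\setminus X$. It contains
$g_s$, $h_s$ and exactly one of $i$ and $j$. By (N2), the other one
belongs to a set of at most $N$ elements. This set depends only on the
frame, the side, and whether the element is the row or the column. There
are $4r\cdot2\cdot2$ such sets, and their union covers all stable pivots
crossing $X$.

The bound on treewidth follows from Fact~\ref{f:mm}, applied to a
hierarchy of $k$-thin sets.
\end{proof}

\subsection{The skeleton detects large rank}

Fix $M\in\{M_1,\dots,M_r\}$. Given a rectangle $(I,J)$, write
$\nu(Y)=\rk M[I\cap Y,J\cap Y]$. If $Z$ is $k$-thin, then for every $Y$
\begin{equation}\label{eq:add}
\bigl|\,\nu(Y)-\nu(Y\cap Z)-\nu(Y\setminus Z)\,\bigr|\le 2k .
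\end{equation}
Indeed, replacing the two blocks that cross $Z$ by zeros makes the matrix
block diagonal, and each of these blocks has rank at most $k$.

\begin{lemma}\label{lem:split}
For $R\ge1$, put $R^+=3k^2R+4k$. Let $(I,J)$ have rank at least $R^+$.
Then there are a $k$-thin set $Z$ and two subrectangles of rank at least
$R$, one with both intervals in $Z$ and the other with both intervals in
$V\setminus Z$.
\end{lemma}
\begin{proof}
In a hierarchy of $k$-thin sets, take a minimal member $Z$ with
$\nu(Z)\ge k^2R$. If $Z$ is a singleton, then $\nu(Z)\le1$. Otherwise
$\nu$ is less than $k^2R$ on both children, and \eqref{eq:add} applies.
In either case $\nu(Z)\le2k^2R+2k$. Applying \eqref{eq:add} with $Y=V$
gives $\nu(V\setminus Z)\ge k^2R$.

Each of $I\cap Z$, $J\cap Z$, $I\setminus Z$ and $J\setminus Z$ is a union
of at most $k$ intervals. Rank is subadditive, so on each side one of the
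at most $k^2$ rectangles has rank at least $R$.
\end{proof}

The two subrectangles are separate. Iterating the lemma yields a function
$f$ such that
\begin{equation}\label{eq:many}
\begin{minipage}{0.8\textwidth}
every rectangle of rank at least $f(p,R)$ contains $p$ pairwise separate
subrectangles of rank at least $R$.
\end{minipage}
\end{equation}

\begin{proposition}\label{prop:hit}
There is a constant $R_0$ such that every rectangle $(I,J)$ of rank at
least $R_0$ contains a stable pivot $(i,j)\in I\times J$.
\end{proposition}
\begin{proof}
Let $R=\max\{f(4kN,k+1),\,3k+N+1\}$ and $R_0=R^+$. By
Lemma~\ref{lem:split}, there are a $k$-thin set $Z$ and subrectangles
$(I_1,J_1)$ inside $Z$ and $(I_2,J_2)$ outside $Z$, both of rank at least
$R$. Choose the frame with matrix $M$ in which $I_1<_1I_2$ and
$J_1<_2J_2$.

By \eqref{eq:many}, the rectangle $(I_1,J_1)$ contains $4kN$ pairwise
separate subrectangles of rank greater than $k$. Choose an anchor in
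each. These anchors lie in $Z^2$, so by (N1) some $4k$ of them have the
same pivots in $(V\setminus Z)^2$. Let $(g,h)$ be one of these $4k$
anchors. It suffices to find a pivot of $(g,h)$ in $I\times J$ whose row
and column both lie outside $Z$.

Let $I'$ run from $g$ to the $<_1$-last element of $I_2$, and let $J'$ run
from $h$ to the $<_2$-last element of $J_2$. Then
$I_2\subseteq I'\subseteq I$ and $J_2\subseteq J'\subseteq J$. Take $\nu$
with respect to $(I',J')$. By Lemma~\ref{lem:piv}(b) and \eqref{eq:add},
the number of pivots of $(g,h)$ in $I'\times J'$ is
\[
\nu(V)\ \ge\ \nu(Z)+\nu(V\setminus Z)-2k\ \ge\ \nu(Z)+R-2k .
\]
The rows of these pivots are independent. So the number of pivots with
row in $Z$ is at most
\[
\rk M[I'\cap Z,J']\ \le\ \nu(Z)+k .
\]
By (N2) and Lemma~\ref{lem:piv}(a), at most $N$ pivots have their row
outside $Z$ and their column in $Z$. At least $R-3k-N\ge1$ pivots remain,
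and they lie in $(V\setminus Z)^2$.
\end{proof}

This gives a converse to the first assertion of
Proposition~\ref{prop:sparse}.

\begin{corollary}\label{cor:transfer}
For each $t$ there is $k'$ such that a set $Y\subseteq V$ is $k'$-thin
whenever the edges of $H$ crossing it can be covered by $t$ vertices.
\end{corollary}
\begin{proof}
At most $2t$ consecutive pairs cross $Y$. Hence $Y$ and its complement are
unions of at most $2t+1$ intervals each. Let $I$ and $J$ be two of these
intervals, on opposite sides.

Suppose that some $M_a[I,J]$ has rank at least $f(t+1,R_0)$. By
\eqref{eq:many} and Proposition~\ref{prop:hit}, there are $t+1$ stable
pivots in $I\times J$ with distinct rows and distinct columns. As
$I\cap J=\emptyset$, they are pairwise disjoint edges of $H$ crossing
$Y$, and $t$ vertices cannot cover them.

Thus all matrices $M_a[Y,V\setminus Y]$ and $M_a[V\setminus Y,Y]$ have
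rank at most $(2t+1)^2f(t+1,R_0)$. Now use Lemma~\ref{lem:thin}(b).
\end{proof}

\subsection{Defining a hierarchy}

\begin{theorem}\label{th:canon}
For all $r$ and $k$ there are $k'$ and an MSO formula $\theta(X)$, without
parameters, with the following property. In every ordered structure of
width at most $k$, the sets satisfying $\theta$ form a hierarchy of
$k'$-thin sets.
\end{theorem}
\begin{proof}
The skeleton is definable, and its treewidth is bounded by
Proposition~\ref{prop:sparse}. By Fact~\ref{f:bp}, a fixed formula with
suitable set parameters $\bar P$ defines in $A$ the sets $V_u$ of a rooted
tree decomposition of $H$ with bags of size at most $t'$. Since $H$ is
connected, $V$ is one of these sets. Let $\cL$ consist of the non-empty
sets $V_u$ and all singletons. Any two members of $\cL$ are nested or
disjoint.

Let $Z\in\cL$ have more than one element, and let $u$ be the lowest node
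with $V_u=Z$. The maximal proper subsets of $Z$ in $\cL$ partition $Z$.
Each of them is a set $V_{u'}$ for a child $u'$ of $u$, or a singleton
from the bag of $u$. List them as $Z_1,\dots,Z_p$ in the order of their
least elements, and add the sets $Z_1\cup\dots\cup Z_q$ for $1<q<p$. Doing
this for every $Z$ turns $\cL$ into a hierarchy. It is defined by a fixed
MSO formula $\theta_0(X,\bar P)$.

Let $Y=Z_1\cup\dots\cup Z_q$ with $1\le q\le p$, and consider an edge $xy$
of $H$ with $x\in Y$ and $y\notin Y$. Either $x$ is in the bag of $u$, or
$x\in V_{u'}\subseteq Y$ for a child $u'$. In the second case, $y$ shares
with $x$ a bag in the subtree at $u'$. It also occurs outside that
subtree, since $y\notin V_{u'}$. So $y$ is in the bag of $u$. Thus this
bag covers all edges crossing $Y$. The edges crossing a singleton are
covered by its element. By Corollary~\ref{cor:transfer}, all members of
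the hierarchy are $k'$-thin for a constant $k'$.

It remains to remove the parameters. MSO can express that the sets
satisfying $\theta_0(X,\bar P)$ form a hierarchy of $k'$-thin sets, and we
have shown that some $\bar P$ has this property. The order $<$ induces an
MSO-definable lexicographic order on tuples of sets. Let $\theta(X)$ say
that $\theta_0(X,\bar P)$ holds for the least such $\bar P$.
\end{proof}

\section{Enumeration}\label{sec:enum}

\subsection{Codes and algebraicity}

Let $A$ be an ordered structure with a hierarchy of $k$-thin sets. Number
the classes of each member in the order of their least elements. The
\emph{code} of $A$ and the hierarchy is the following labelled binary
tree.
\begin{itemize}
\item Its nodes are the members of the hierarchy. The left child of $Z$
is the child containing $\min Z$.
\item A leaf $\{x\}$ records the loops at $x$.
\item An inner node $Z$ with children $Z_1$ and $Z_2$ records, for each
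class of $Z_1$ and of $Z_2$, the number of the class of $Z$ containing
it. For each class of $Z_1$ and each class of $Z_2$, it also records the
relations that hold between their elements, including the order.
\end{itemize}
These data are well defined by the definition of classes. We write them
as tables indexed by $\{1,\dots,k\}$, with a fixed value in unused
entries. The labels then come from a finite alphabet $\Gamma_k$.

Any binary tree $T$ with such labels at its leaves and inner nodes can be
\emph{decoded} into a structure $A_T$ on its leaves. Loops are read at the
leaves. For distinct leaves $x$ and $y$, start with class number $1$ at
each, and propagate the numbers upwards through the tables. At the least
common ancestor, look up the relations between $x$ and $y$. This is an
MSO interpretation, and decoding a code returns the original structure
up to isomorphism.

\begin{theorem}\label{th:alg}
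Every MSO-definable class of ordered structures of bounded width has an
algebraic generating function.
\end{theorem}
\begin{proof}
Let $\varphi$ define the class, and take $\theta$ and $k'$ from
Theorem~\ref{th:canon}. Give each member the code determined by the
hierarchy that $\theta$ defines. Isomorphic members get the same code, and
the code determines the member up to isomorphism. So the isomorphism
types of size $n$ are in bijection with the codes with $n$ leaves.

A tree $T$ over $\Gamma_{k'}$ is one of these codes exactly when:
\begin{enumerate}[(a)]
\item $A_T$ is an ordered structure satisfying $\varphi$;
\item the sets satisfying $\theta$ in $A_T$ are the sets of leaves below
the nodes of $T$;
\item the order of the children and the label at each node are those
prescribed by $A_T$ and this hierarchy.
\end{enumerate}
Since decoding is an MSO interpretation, (a) and (b) are MSO properties of
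$T$. So is (c), because each of the at most $k'$ numbered classes of a set
is first-order definable from that set.

By Fact~\ref{f:tw}, a deterministic bottom-up automaton accepts exactly
these trees. Let $F_q(z)$ count, by number of leaves, the trees that
evaluate to the state $q$. By determinism,
\begin{equation}\label{eq:system}
F_q=a_q\,z+\sum_{q',q''}b_{q,q',q''}\,F_{q'}F_{q''} .
\end{equation}
Here $a_q$ counts the leaf labels leading to $q$, and $b_{q,q',q''}$
counts the inner labels leading from $(q',q'')$ to $q$. This system has a
unique solution in power series without constant term, and its components
are algebraic (see \cite[Section~VII.6]{FS}). The generating function of
the class is the sum of the $F_q$ over the accepting states.
\end{proof}

We can now answer the question of Brignall and Vatter.

\begin{theorem}\label{th:main}
Let $\cC$ be a hereditary lwqo class of ordered structures, for instance
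an lwqo permutation class. Then $\cC$ and all its hereditary subclasses
have algebraic generating functions. So does every upward closed set of
configurations over $\cC$, for every finite set of values.
\end{theorem}
\begin{proof}
The class is definable by Proposition~\ref{prop:def}(b) and has bounded
width by Proposition~\ref{prop:width}. Hence Theorem~\ref{th:alg} applies.
Hereditary subclasses are again lwqo.

Regard a configuration as an ordered structure with one additional
relation for each value, consisting of loops. Loops do not affect the
width. By both parts of Proposition~\ref{prop:def}, an upward closed set
of configurations is a definable class, and Theorem~\ref{th:alg} applies
to it as well.
\end{proof}

In the setting of \cite{GR}, take an array-based system with enumerated
data whose finite index structures form such a class. Its backward
reachable configurations are upward closed. Counted by the number of
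indexes, they therefore have an algebraic generating function.

\subsection{Growth rates and computation}

\begin{corollary}
If an infinite lwqo permutation class has $c_n$ members of length $n$,
then $c_n^{1/n}$ converges to an algebraic number.
\end{corollary}
\begin{proof}
The generating function is algebraic and is not a polynomial. By
\cite[Theorem~D]{F},
\[
c_n=\beta^nn^s\Bigl(\sum_{j=1}^dC_j\omega_j^n+o(1)\Bigr),
\]
where $\beta>0$ is algebraic, the $\omega_j$ are distinct and of modulus
$1$, and the $C_j$ are non-zero. The Vandermonde matrix of the $\omega_j$
is invertible. Hence there is $\varepsilon>0$ such that, among any $d$
consecutive values of $n$, the sum has modulus at least $\varepsilon$ for
one of them. Deleting the largest entry shows that
$c_{n+1}\le(n+1)c_n$. Together these facts bound $c_n$ from below by
$\beta^n$ divided by a polynomial in $n$, for large $n$. The displayed
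formula gives the matching upper bound.
\end{proof}

The equations can be found without knowing a bound on the width in
advance.

\begin{theorem}\label{th:eff}
There is a procedure whose input is a finite list of forbidden ordered
structures, and which terminates iff the class $\cC$ they define has
bounded width. On termination it returns a system \eqref{eq:system} for
the generating function of $\cC$. In particular, it terminates whenever
$\cC$ is lwqo.
\end{theorem}
\begin{proof}
Enumerate all pairs $(k,\theta)$ with $k\ge1$ and $\theta(X)$ an MSO
formula. Let $\sigma$ be the sentence saying that $\theta$ defines a
hierarchy of $k$-thin sets, and put $\ell=4^{r+1}k+1$. Using
Fact~\ref{f:tw}, test whether some tree over $\Gamma_\ell$ decodes to a
member of $\cC$ violating $\sigma$. Stop at the first pair for which there
is no such tree.

For that pair, every member of $\cC$ satisfies $\sigma$. Otherwise take a
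smallest counterexample $A$. If $A$ has one element, its width is $1$. If
not, then $A-x$ satisfies $\sigma$ for any element $x$, and so it has a
hierarchy of $k$-thin sets. Add $\{x\}$ and $V$ to this hierarchy. The new
element splits each class of an old member into at most $4^{r+1}$ parts,
and adds at most one class to its complement. In both cases $A$ has width
at most $\ell$. It therefore has a code over $\Gamma_\ell$, which the test
would have found.

So $\cC$ has bounded width, and the construction in the proof of
Theorem~\ref{th:alg}, carried out with this $\theta$, computes the system.
Conversely, if $\cC$ has bounded width, then Theorem~\ref{th:canon}
provides a pair at which the procedure stops.
\end{proof}

\section{Discussion}\label{sec:disc}

We have shown that labelled well-quasi-ordering forces algebraic
enumeration for hereditary classes of ordered binary structures. The
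statement is sharp in three respects.
\begin{itemize}
\item The labels cannot be dropped, by \cite{BV2}.
\item The order cannot be dropped. Disjoint unions of cliques are labelled
well-quasi-ordered, but they are counted by the partition numbers, whose
generating function is not algebraic.
\item Algebraic cannot be improved to rational. The separable permutations
are lwqo and are counted by the large Schr\"oder numbers.
\end{itemize}
The preprint \cite{DMT} is used only in Proposition~\ref{prop:width}.
Theorems~\ref{th:canon} and~\ref{th:alg} do not depend on it.

\subsection{Related work}

The first line of related work is enumerative. Albert and Atkinson
\cite{AA} proved algebraicity for classes with finitely many simple
permutations, and Oudrar and Pouzet \cite{OP} extended this to ordered
binary structures. The closest general theorem known to us is that of
Albert, Ru\v skuc and Vatter \cite{ARV}, on subclasses of the substitution
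closure of a geometric grid class. These permutation classes are lwqo
\cite{BV1}, so Theorem~\ref{th:main} contains that result and assumes no
particular decomposition. Braunfeld \cite{Br} used MSO to select unique
word encodings in geometric grid classes and to compute their generating
functions. Section~\ref{sec:enum} follows the same pattern with trees,
which Theorem~\ref{th:canon} makes possible.

The second line concerns the structure of labelled well-quasi-ordered
classes. Finiteness of the set of forbidden substructures goes back to
\cite{P}, and the use of diagrams to describe upward closed sets of
configurations is taken from \cite{GR}. Dumas and Lopez \cite{DL} analysed
such graph classes under the assumption of bounded clique-width, and
\cite{DMT} showed that this assumption always holds. The latter paper
deduces an exponential upper bound on the number of members, but not the
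nature of their generating function.

The third line concerns definable decompositions. We rely on \cite{BP} for
bounded treewidth. Compared with \cite{BGP}, Theorem~\ref{th:canon} allows
arbitrary branching, but it requires an order, and the width is measured
with the order included. For permutations, the skeleton could be replaced
by the graph joining entries that are consecutive in position or in
value, as studied by Ahal and Rabinovich \cite{AR}. A general ordered
structure has no second order to supply such a graph, and stable pivots
take its place. Pivots themselves are classical \cite{DPS}. To our
knowledge, the stability condition and Propositions~\ref{prop:sparse}
and~\ref{prop:hit} are new.

\subsection{Future work}

We see three directions. First, our argument treats binary relations
only, because pivots are defined for matrices, and it would be useful to
have a substitute in higher arity. Second, we do not obtain definable
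decompositions for unordered graphs of bounded clique-width: the order is
needed both to define pivots and to find a rectangle that a thin set does
not cut. Third, the procedure of Theorem~\ref{th:eff} is far from
practical, and we have no useful bound on the degree of the resulting
algebraic function.

\appendix
\section{Omitted Proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:fv}]
Colour the elements of $X$ and of $V\setminus X$ by their classes, using
disjoint sets of $k$ colours. The relations between an element of $X$ and
an element outside $X$ depend only on their colours. The structure is
therefore obtained from the disjoint union of the two coloured
substructures by a quantifier-free interpretation. Let $q$ be the
quantifier rank of $\varphi$. Its translation through this interpretation
also has quantifier rank $q$.

The rank-$q$ MSO type of a disjoint union is determined by the rank-$q$
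types of its two parts \cite{M}. Hence, if $\bar a$ and $\bar a'$ have the
same rank-$q$ type in the coloured substructure on $X$, then
$\varphi(\bar a;\bar b)$ and $\varphi(\bar a';\bar b)$ are equivalent for
every $\bar b$ from $V\setminus X$. The number of such types is bounded in
terms of $q$, $k$, the length of $\bar x$ and the signature.
\end{proof}

\end{document}
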